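\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{remark}[definition]{Remark}
\def\R{\mathbb R}\def\E{\mathbb E}\def\eps{\varepsilon}
\def\ad{\operatorname{ad}}\def\Ad{\operatorname{Ad}}
\def\ev{\mathrm{ev}}\def\err{\mathrm{err}}\def\dist{\mathrm{dist}}
\def\ff{\mathbf f}\def\BB{\mathbf B}
\def\fz{\mathfrak z}\def\fn{\mathfrak n}\def\fa{\mathfrak a}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cU{\mathcal U}\def\cV{\mathcal V}
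\def\cX{\mathcal X}

\title{The central limit theorem for higher rank unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider unipotent flows $\exp(tU)$ on finite volume quotients of simple Lie groups of
higher rank. If $(\ad U)^6\neq0$, we prove that the flow and its time one map satisfy the
classical central limit theorem for all smooth observables. This covers the regular
unipotent flow on $SL_n(\R)/\Gamma$ for every $n\ge4$. The proof uses moments only up to
order four. Every limit law extends to a stationary random field with spectrum on the cone
over the moment curve, and we show that such a field is Gaussian by comparing two bounds on
the complexity of an extremal counterexample.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns fluctuations of ergodic integrals of unipotent flows. These flows have
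zero entropy and their orbits separate polynomially, so the usual methods for proving the
central limit theorem (CLT) do not apply. We show that in higher rank many of them satisfy
the classical CLT nevertheless.

\subsection{Results}
Let $G$ be a connected simple linear Lie group of real rank at least two, $\Gamma$ a lattice
in $G$, and $\mu$ the Haar probability measure on $G/\Gamma$. Let $C_b^\infty$ be the space of
real functions on $G/\Gamma$ which are bounded together with all their Lie derivatives.

\begin{definition}
Let $U$ be a nilpotent element of the Lie algebra of $G$. The \emph{depth} of the flow
$u_t=\exp(tU)$ is the largest $D$ such that $(\ad U)^D\ne0$.
\end{definition}

We treat the flow and its time one map together. In integrals along orbits, $dt$ is either
Lebesgue measure on $\R$ or counting measure on $\mathbb Z$. For $\varphi\in C_b^\infty$ of zero
mean put
$$S_T(x)=\int_{[0,T)}\varphi(u_tx)\,dt,\qquad
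\sigma^2(\varphi)=\int\mu(\varphi\cdot\varphi\circ u_t)\,dt .$$
The point $x$ is distributed according to $\mu$.

\begin{theorem}\label{ThMain}
Suppose that $u_t$ has depth at least $6$. Then for every $\varphi\in C_b^\infty$ of zero mean,
$S_T/\sqrt T$ converges as $T\to\infty$ to the normal law with zero mean and variance
$\sigma^2(\varphi)$. More generally, the finite dimensional distributions of
$(S_{sT}/\sqrt T)_{0\le s\le1}$ converge to those of Brownian motion with this variance.
The form $\sigma^2$ is not identically zero.
\end{theorem}

A unipotent matrix whose largest Jordan block has size $p$ has depth $2p-2$. Hence we get

\begin{corollary}
Let $\Gamma$ be a cocompact lattice in $SL_n(\R)$ and let $u$ be a unipotent matrix with a Jordan
block of size at least $4$. Then $x\mapsto ux$ is a real analytic, volume preserving, mixing
diffeomorphism of zero topological entropy which satisfies the classical CLT.
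\end{corollary}

Theorem \ref{ThMain} is deduced from a result on random fields. Let $P_D$ be the space of real
polynomials of degree at most $D$, and let $\ev_t^{(l)}\in P_D^*$ be the functional
$q\mapsto q^{(l)}(t)$, with $\ev_t=\ev_t^{(0)}$. Fix $a_0\ge1$ and for $I\subset[0,1]$ put
$$\Sigma_I=\{a\,\ev_t:\ t\in I,\ a_0^{-1}\le|a|\le a_0\},\qquad\Sigma=\Sigma_{[0,1]}.$$

\begin{definition}
A \emph{system} is a standard probability space $\Omega$ with a measure preserving action
$(\tau_x)_{x\in P_D}$. The \emph{spectrum} of $v\in L^2(\Omega)$ is the support of its spectral
measure on $P_D^*$. We denote by $\Pi_I$ the spectral projection corresponding to $\Sigma_I$.
\end{definition}

\begin{theorem}\label{ThCone}
Let $D\ge6$ and let $v$ be a real $L^2$ function on a system. Suppose that

(a) the spectrum of $v$ is contained in $\Sigma$;

(b) $\|\Pi_Iv\|_2^2\le|I|$ for every interval $I$;

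(c) $\|\Pi_Iv\|_4^4\le3\|\Pi_Iv\|_2^4$ for every interval $I$.

\noindent Then the variables $\Pi_Iv$ are jointly Gaussian with zero mean.
\end{theorem}

\begin{remark}
We do not claim that the bound $6$ is optimal. Flows of smaller depth, which include root
subgroups and all unipotent flows in $SL_3(\R)$, are not covered. The proof gives no rate of
convergence.
\end{remark}

\subsection{Discussion}
The unipotent flows whose fluctuations are best understood are the horocycle flows. Their
ergodic integrals were described by Flaminio and Forni \cite{FF}. The limit laws found by
Bufetov and Forni \cite{BF} on compact surfaces have compact support, so the CLT fails there.
Bj\"orklund and Gorodnik \cite{BG} proved the CLT for actions which are exponentially mixing of
all orders, and for unipotent flows sampled at lacunary times. Their method needs all
cumulants, while polynomial mixing controls at best finitely many.

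Whether a smooth system of zero entropy can satisfy the classical CLT for all smooth
observables is a question going back to Thouvenot. Dolgopyat, Dong, Kanigowski and N\'andori
\cite{DDKN1} constructed $C^r$ diffeomorphisms with this property for every finite $r$.
Dolgopyat, Fayad and Kanigowski \cite{DFK} constructed smooth flows of zero metric entropy.
Recently Colbrook and Stepaniants \cite{CS} obtained real analytic flows and diffeomorphisms
of zero topological entropy. These examples are built from skew products, and their
randomness comes from long excursions of a cocycle along an exponentially mixing action in
the fiber. To our knowledge, Theorem \ref{ThMain} is the first proof of the classical CLT for a
unipotent flow.

Theorem \ref{ThCone} is related to the theorem of Foia\c s and Str\u atil\u a \cite{FS}, by
which an ergodic process with continuous spectral measure on a symmetrized Kronecker set is
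Gaussian. In contrast with Kronecker sets, $\Sigma$ carries many additive relations.

The proof goes by contradiction. We take a field which is as far from Gaussian as possible and
show that its joinings close to the diagonal come from a Lie group of symmetries
(Section \ref{ScSym}). Nearby realizations then separate polynomially along this group. This
bounds the number of realizations from above (Section \ref{ScUpper}). On the other hand, the
symmetries produce more realizations than this bound allows (Section \ref{ScLower}).

Several ingredients come from elsewhere. Showing by a second moment computation that a
conditional variance is constant, and then proving a conditional CLT, is the scheme used for
random sceneries in \cite{Bolt,DDKN2}. We use it to pass to ergodic components. The $L^4$
computation in Lemma \ref{LmWick} is of the kind found in \cite{Zyg}. Following two nearby
points until they separate is Ratner's method \cite{Rat}, and our notion of complexity is a
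version of slow entropy \cite{KT}. Lemma \ref{LmTransport}(b) is a compensated compactness
argument \cite{Tar}. The escape estimate \eqref{Escape} is modelled on those in the solution of
Hilbert's fifth problem \cite{Tao}.

\section{Fourth moments on the cone}

Functions on a system are real, $\|\cdot\|$ is the $L^2$ norm, and $\cI$ is the $\sigma$-algebra of
invariant sets. We often use the fact that the spectrum of a product of two $L^4$ functions with
compact spectra lies in the sum of their spectra.

Let $V^0(\Omega)$ be the linear space of functions $v$ with spectrum in $\Sigma$ such that
$\sup_I\|\Pi_Iv\|_4^4/|I|^2<\infty$, and let $V(\Omega)$ be its closure in $L^2$. These spaces are
preserved by the $\Pi_I$ and by all automorphisms commuting with $\tau$. We call $v$
\emph{admissible} if $\Omega$ is ergodic, $v\in V(\Omega)$, and $\|\Pi_Iv\|^2\le|I|$ for all $I$.

\begin{lemma}\label{LmWick}
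(a) For $v_1,\dots,v_4\in V^0(\Omega)$,
$$\E(v_1v_2v_3v_4|\cI)=\sum_{\text{three pairings}}\E(v_iv_j|\cI)\,\E(v_kv_l|\cI).$$
If $\Omega$ is ergodic, this holds on $V(\Omega)$. In particular $\|v\|_4^4=3\|v\|^4$ there.

(b) If $v$ satisfies the assumptions of Theorem \ref{ThCone}, then on almost every ergodic
component $v$ is admissible and each $\Pi_Iv$ has the same norm as on $\Omega$.
\end{lemma}

\begin{proof}
(a) We may multiply $v_1$ by the indicator of an invariant set, so it suffices to compare
expectations. Divide $[0,1]$ into $n$ equal intervals and expand the left side into the terms
$\E\prod_j\Pi_{I_j}v_j$. Shrinking the intervals slightly changes the factors little in $L^4$, so in
each term we may assume that distinct intervals have disjoint closures.

Evaluations at four distinct points are linearly independent. Hence a term in which some
interval occurs exactly once vanishes, because $0\notin\sum_j\Sigma_{I_j}$. If
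$I_1=I_2\ne I_3=I_4$, the spectra of the two products meet only at $0$, so each product may be
replaced by its conditional expectation. The terms with four equal intervals contribute
$O(1/n)$, and so do the corresponding terms on the right side. Since
$\E(\Pi_Iv_i\,\Pi_Jv_j|\cI)=0$ for disjoint $I,J$, the formula follows as $n\to\infty$. In the ergodic
case it shows that the $L^2$ and $L^4$ norms are equivalent on $V^0$, so it extends to $V$.

(b) By (a), $\|\Pi_Iv\|_4^4=3\|\E((\Pi_Iv)^2|\cI)\|^2$. Assumption (c) therefore forces the
conditional variance to be constant. By (a) again, $\E((\Pi_Iv)^4|\cI)\le3|I|^2$. Use this for
intervals with rational endpoints, and note that spectral supports are inherited by almost
every component.
\end{proof}

\section{Unipotent flows}

\subsection{Reduction to fields on the cone}
Here we derive Theorem \ref{ThMain} from Theorem~\ref{ThCone}.

Let $K_G$ be a maximal compact subgroup of $G$. By Oh's theorem \cite[Theorem 1.1]{Oh}, applied to
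the highest root, the matrix coefficient of two $K_G$-finite unit vectors $\varphi,\psi$ of zero
mean is $O_\eps(\|\Ad g\|^{-1/2+\eps})$ times
$(\dim\langle K_G\varphi\rangle\dim\langle K_G\psi\rangle)^{1/2}$. Summing over $K_G$-types gives
\begin{equation}\label{Decay}
|\mu(\varphi\circ g\cdot\psi)|\le C\|\Ad g\|^{-5/12}\|\varphi\|_{(\ell)}\|\psi\|_{(\ell)},
\end{equation}
where $\|\cdot\|_{(\ell)}$ is the $L^2$ Sobolev norm of order $\ell=\lfloor\dim K_G/2\rfloor+1$.
Let $D\ge6$ be the depth. Then correlations of $u_t$ are $O(|t|^{-5/2})$. Thus
$\sigma(\varphi,\psi)=\int\mu(\varphi\circ u_t\cdot\psi)dt$ converges,
$\|S_T\|^2/T\to\sigma^2(\varphi)$, and for any family $\varphi_t$ of zero mean functions and $T\ge1$,
\begin{equation}\label{VarBound}
\Big\|\int_{[0,T)}\varphi_t\circ u_t\,dt\Big\|\le C\sqrt T\sup_t\|\varphi_t\|_{(\ell)} .
\end{equation}

Include $U$ in an $\mathfrak{sl}_2$-triple. The weights of the adjoint representation lie in
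$[-D,D]$. Take $Y_0\ne0$ of weight $-D$ and put $W=(\ad U)^DY_0\neq0$, $w_s=\exp(sW)$. Then
$[U,W]=0$ and $(\ad W)^3=0$. For $q\in P_D$ let $Y(q)=\sum_jq^{(j)}(0)(\ad U)^{D-j}Y_0$. Since
$[U,Y(q)]=Y(q')$,
\begin{equation}\label{Shear}
\Ad(u_t)Y(q)=q(t)W+\sum_{j\ge1}q^{(j)}(t)(\ad U)^{D-j}Y_0 .
\end{equation}
Call $\varphi\in C_b^\infty$ \emph{band limited} if its spectrum for the flow $w_s$ is a compact
subset of $\R\setminus\{0\}$. The next two lemmas are proved in \S\ref{SSApprox} and
\S\ref{SSFourth}.

\begin{lemma}\label{LmApprox}
For every $\varphi\in C_b^\infty$ of zero mean there are band limited functions $\varphi_A$ with
$\sigma^2(\varphi-\varphi_A)\to0$ as $A\to\infty$.
\end{lemma}

\begin{lemma}\label{LmFourth}
If $\varphi$ is band limited, then $\mu(S_T^4)/T^2\to3\sigma^4(\varphi)$.
\end{lemma}

\begin{proof}[Proof of the convergence in Theorem \ref{ThMain} assuming Theorem \ref{ThCone}]
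By Lemma \ref{LmApprox} we may assume that $\varphi$ is band limited. We normalize it so that
$\sigma^2(\varphi)\le1$. For an interval $I\subset[0,1]$ and $q\in P_D$ put
$$F_T^I(q)=T^{-1/2}\int_{TI}\varphi\circ(w_{q(t/T)}u_t)\,dt .$$
If $g=\exp Y(q_1(\cdot/T))$, then $u_tgu_{-t}=\exp(q_1(t/T)W+O(1/T))$ for $0\le t\le T$ by
\eqref{Shear}. So \eqref{VarBound} gives
$$\|F_T^I(q)\circ g-F_T^I(q+q_1)\|\to0 .$$
It also shows that $q\mapsto F^I_T(q)\in L^2$ is locally Lipschitz, uniformly in $T$. Hence every
sequence $T\to\infty$ has a subsequence along which the fields $F_T^I(q)$ converge jointly in law
to fields $v^I(q)$ that are jointly stationary in $q$. They define a system. Write $v^I=v^I(0)$
and $v=v^{[0,1]}$.

By Lemma \ref{LmFourth} and the last display, the squares of the $F_T^I(q)$ are uniformly
integrable. Thus
$$\E\,v^I(q)v^I=\int_I\sigma(\varphi\circ w_{q(s)},\varphi)\,ds
=\int_I\int e^{iaq(s)}\,dm(a)\,ds ,$$
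where $m$ is given by Bochner's theorem. It has mass $\sigma^2(\varphi)$ and is supported in the
spectrum of $\varphi$. So, for a suitable $a_0$, the spectral measure of $v^I$ is carried by
$\Sigma_I$. As $v^I$ is additive in $I$, we get $v^I=\Pi_Iv$ and $\|v^I\|^2=\sigma^2(\varphi)|I|$.
This gives (a) and (b) of Theorem \ref{ThCone}. Property (c) follows from Lemma \ref{LmFourth} and
Fatou's lemma. Hence the $v^I$ are jointly Gaussian, and their covariances are those of
Brownian increments.
\end{proof}

\subsection{Proof of Lemma \ref{LmApprox}}\label{SSApprox}
Let $\vartheta$ be an even Schwartz function whose Fourier transform is compactly supported and
equals $1$ near $0$. Put $\vartheta_A=A^{-1}\vartheta(\cdot/A)$ and
$\varphi_A=\vartheta_{1/A}*\varphi-\vartheta_A*\varphi$, where convolution is along $w_s$. This
function is band limited. Since $\vartheta_{1/A}*\varphi\to\varphi$ in all Sobolev norms, it remains
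to show that
$$\sigma^2(\vartheta_A*\varphi)=\int\Big[\int(\vartheta*\vartheta)_A(s)\,
\mu(\varphi\circ(u_tw_s)\cdot\varphi)\,ds\Big]dt$$
tends to zero. By \eqref{Decay} the bracket tends to zero for each $t$. Some matrix entry of
$\Ad(u_tw_s)$ is a polynomial $p(s)$ of degree at most $2$ with $|p(0)|\ge c(1+|t|)^D$. The
average of $|p|^{-5/12}$ over any interval centered at $0$ is at most $C|p(0)|^{-5/12}$, because
$2\cdot\frac5{12}<1$. So the bracket is $O((1+|t|)^{-5/2})$ uniformly in $A$, and dominated
convergence applies. \qed

\subsection{Proof of Lemma \ref{LmFourth}}\label{SSFourth}
Let $t_1\le\dots\le t_4$ and $L=\max(t_2-t_1,t_4-t_3)$. We claim that for every $N$
\begin{equation}\label{FourPoint}
\Big|\mu\Big(\prod_i\varphi\circ u_{t_i}\Big)\Big|\le C_N(1+L)^{-N}.
\end{equation}
By symmetry assume $L=t_2-t_1\ge1$. Let $q(t)=\prod_{i=2}^4\frac{t-t_i}{t_1-t_i}$. Since
$t_3-t_1\ge(t_4-t_1)/2$, all derivatives of $q$ are $O(1/L)$ on $[t_1,t_4]$. By \eqref{Shear},
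$\Ad(u_{t_i})Y(q)$ equals $W+O(1/L)$ for $i=1$ and $O(1/L)$ for $i>1$.

Consider $\mu(\prod_i\varphi_i\circ u_{t_i})$ with $\varphi_i\in C_b^\infty$, $\varphi_1=W\psi$ and
$\psi\in W^{j-1}C_b^\infty$. The derivative along $Y(q)$ of
$\psi\circ u_{t_1}\prod_{i>1}\varphi_i\circ u_{t_i}$ has zero integral. Hence our integral is a
combination, with coefficients $O(1/L)$, of finitely many integrals of the same type. Since
$(\ad W)^3=0$, any Lie derivative maps $W^{j-1}C_b^\infty$ into $W^{j-3}C_b^\infty$. So the first
function in each new integral lies in $W^{j-3}C_b^\infty$. A band limited function lies in
$W^jC_b^\infty$ for every $j$, and $N$ iterations give \eqref{FourPoint}.

By \eqref{FourPoint}, the quadruples with $L>L_0$ contribute $O(T^2/L_0)$ to $\mu(S_T^4)$. All but
$O_{L_0}(T)$ of the others split uniquely into two close pairs. There are three pairings, and by
mixing the correlation factorizes as the pairs move apart. Let $T\to\infty$ and then
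$L_0\to\infty$. \qed

\subsection{The variance}
We prove the last claim of Theorem \ref{ThMain}. Let $n=\dim G$. The Lie algebra contains
irreducible $\mathfrak{sl}_2$-modules of dimensions $3$ and $D+1$, so $n\ge10$. Also
$2\ell\le\dim K_G+2\le n$. Let $\psi\ge0$ be a bump function of height $1$ on a ball of small
radius $r$, and let $\varphi=\psi-\mu(\psi)$. Use positivity of $\psi$ for $|t|\le R$ and
\eqref{Decay} for $|t|>R$. This gives
$$\sigma^2(\varphi)\ge cr^{n+1}-Cr^{2n}R-Cr^{n-2\ell}R^{-3/2}.$$
For $R=r^{2-n}$ both negative terms are $O(r^{n+2})$. So $\sigma^2(\varphi)>0$ for small $r$.

\section{Symmetries of an extremal field}\label{ScSym}

\subsection{Reduction to complexity bounds}
Here we prove Theorem \ref{ThCone}. By Lemma \ref{LmWick}(b), it suffices to show that every
admissible function is Gaussian with zero mean. Indeed, this can then be applied on the ergodic
components to small linear combinations of the $\Pi_Iv$.

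In a self-joining of $\Omega$ we write $v$ and $\tilde v$ for the two copies of a function $v$. A
closed subspace $\cV\subset V(\Omega)$ preserved by the $\Pi_I$ is a direct integral
$\int_0^1\cV_t\,dt$, in which $\Pi_I$ is multiplication by $1_I$. We write $v_t$ for the components
of $v$.

\begin{proposition}\label{PrSym}
Suppose that some admissible function is not Gaussian with zero mean. Then there are an ergodic
system $\Omega$, a connected Lie group $Z$ of automorphisms of $\Omega$ with Lie algebra $\fz$, and a
finite tuple $\ff$ of admissible functions which are $C^1$ vectors for $Z$, such that:

(Z1) $\tau_x=\exp\iota_0(x)$, where $\iota_0$ is a nonzero linear map from $P_D$ to the center of
$\fz$.

(Z2) Let $\cV$ be the smallest closed subspace which contains the entries of $\ff$ and is
preserved by $Z$ and the $\Pi_I$. For a.e.\ $t$, the space $\fn_t=\{X\in\fz:(X\ff)_t=0\}$ is an ideal
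acting trivially on $\cV_t$. Moreover $X\ff=0$ only for $X=0$.

(Z3) There are $\delta_1,C>0$ such that every ergodic self-joining with
$\|\tilde\ff-\ff\|<\delta_1$ satisfies $\tilde\ff=e^X\ff$ for some $X$ with
$|X|\le C\|\tilde\ff-\ff\|$.
\end{proposition}

The proof is in \S\ref{SSSym}. Fix such $\Omega,Z,\ff$. A linear map $\iota:P_d\to\fz$ has
\emph{order at most $r$} if, for a.e.\ $t$, we have $\iota(q)\in\fn_t$ for all $q(s)$ divisible by
$(s-t)^{r+1}$. If also $\iota\ne0$, we call it a \emph{chain of type $(d,r)$}. Since the spectrum of
$\cV$ lies in $\Sigma$, the map $\iota_0$ is a chain of type $(D,0)$. Put
$$\Phi(d,r)=d-3(r+2).$$

\begin{lemma}\label{LmChain}
(a) If there is a chain of type $(d,r)$, then $d+1-r\le\dim\fz$.

(b) Let $A:P_{d_1}\times P_{d_2}\to\fz$ be a nonzero bilinear map of order at most $r_i+1$ in the
$i$-th variable. Then for some $j\ge0$ there is a chain of type $(d,r)$ with $d=d_1+d_2-2j$ and
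$\Phi(d,r)=\Phi(d_1,r_1)+\Phi(d_2,r_2)+j$.
\end{lemma}

\begin{proof}
(a) Suppose that the kernel contains $r+1$ independent polynomials. Their Wronskian is nonzero
for a.e.\ $t$, so every $q$ has the same $r$-jet at $t$ as some element of the kernel. Then
$\iota(q)\in\fn_t$ for a.e.\ $t$, and $\iota=0$ by (Z2).

(b) Regard $A$ as a linear map on polynomials in $(s_1,s_2)$ of bidegree at most $(d_1,d_2)$. Let
$j$ be the largest integer such that $A$ does not vanish on all multiples of $(s_1-s_2)^j$. The
formula $\iota(p(s,s))=A((s_1-s_2)^jp)$ then defines a nonzero map on $P_{d_1+d_2-2j}$.

For a.e.\ $t$, the map $A$ sends into $\fn_t$ every monomial in $s_1-t,\,s_2-t$ of total degree
greater than $r_1+r_2+2$. The polynomial $(s-t)^n$ is the restriction to the diagonal of such a
monomial of degree $n$. Hence $\iota$ has order at most $r=r_1+r_2+2-j$, and $r\ge0$ because
$\iota\ne0$.
\end{proof}

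We have $\Phi(D,0)=D-6\ge0$. By (a), chains with $\Phi\ge0$ have only finitely many types. Among
them fix a chain $\iota$ of type $(d,r)$ for which the pair $(\Phi,d)$ is lexicographically largest.
Then $d\ge3r+6$, and by (b),
\begin{equation}\label{NoBilinear}
\begin{gathered}
\text{there are no nonzero bilinear maps }P_d\times P_d\to\fz\text{ of orders at most }(r+1,r+1),\\
\text{or }P_D\times P_d\to\fz\text{ of orders at most }(1,r+1).
\end{gathered}
\end{equation}

Let $\cV^0\subset\cV$ be the space of vectors invariant under $\exp\iota(P_d)$. Let $\cC$ be the space
of linear maps $\kappa:P_d\to\fz$ of order at most $r+1$ such that the entries of $\kappa(q)\ff$ are
orthogonal to $\cV^0$ for all $q$. Put
$$\rho=\dim\cC,\qquad\fa=\operatorname{span}\{\kappa(q):\ \kappa\in\cC,\ q\in P_d\}.$$
We have $\rho\ge1$ because $\iota\in\cC$. Since $\fn_t$ is an ideal, \eqref{NoBilinear} applies to
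$[\kappa_1(\cdot),\kappa_2(\cdot)]$. So $\fa$ is abelian. By \cite{Mac} we may realize the action of
$P_D\times\fa$ on the points of $\Omega$, with $(e^Yv)(\xi)=v(e^Y\xi)$.

Fix Euclidean norms on all finite dimensional spaces, and a smooth function $\chi$ supported in
the unit ball of $P_d$ with $\int\chi^2=1$. For $\xi\in\Omega$ let $[v]_M(\xi)\in L^2(P_d)$ be the
function $y\mapsto\chi(y)\,v(e^{M\iota(y)}\xi)$. We use the same notation for tuples.

\begin{definition}
The tuple $\ff$ has \emph{complexity at most $\beta$} if for large $M$ there are sets $\cN_M$ with at
most $M^\beta$ elements such that $\E\,\dist([\ff]_M,\cN_M)^2\to0$ as $M\to\infty$.
\end{definition}

\begin{proposition}\label{PrUpper}
The tuple $\ff$ has complexity at most $\beta$ for every $\beta>\rho$.
\end{proposition}

\begin{proposition}\label{PrLower}
If $\ff$ has complexity at most $\beta$, then $\beta\ge\rho\,\dfrac{d-2r-2}{r+2}$.
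\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThCone} assuming Propositions \ref{PrSym}, \ref{PrUpper} and
\ref{PrLower}]
Since $\rho\ge1$ and $d-2r-2\ge r+4$, the last two propositions contradict each other. So the
hypothesis of Proposition \ref{PrSym} is false.
\end{proof}

\subsection{Proof of Proposition \ref{PrSym}}\label{SSSym}

\subsubsection*{Step 1. Maximizers}
Choose $g(u)=\cos(su+\theta)$ so that
$$\Psi(v)=\E g(v)-\gamma(\|v\|^2),\qquad\gamma(u)=e^{-s^2u/2}\cos\theta,$$
is positive for some admissible $v$. Let $\Psi_*>0$ be the supremum of $\Psi$ over all admissible
functions on all ergodic systems. An admissible function with $\Psi=\Psi_*$ is a \emph{maximizer}.

Maximizers exist. Indeed, if $\Psi(v_n)\to\Psi_*$, a subsequence of the fields $v_n\circ\tau_x$
converges in law to a stationary field $v\circ\tau_x$. The covariances converge because the $L^4$
norms are bounded. The bound $\|\Pi_Iv_n\|^2\le|I|$ allows us to approximate $\Pi_Iv_n$, uniformly in
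$n$, by a fixed finite combination of translates of $v_n$. So $\Pi_Iv_n\to\Pi_Iv$ in law, and $v$
satisfies the assumptions of Theorem \ref{ThCone}. By Lemma \ref{LmWick}(b), $\Psi(v)=\Psi_*$ is the
average of the values of $\Psi$ on the ergodic components. Almost every component gives a
maximizer.

\subsubsection*{Step 2. Nearby maximizers}
Let $f$ be a maximizer. By Lemma \ref{LmWick}(a), $\Psi$ has a Lipschitz second derivative on the
unit ball of $V(\Omega)$. Since $g''=-s^2g$ and $2\gamma'=-s^2\gamma$,
$$\Psi''(f)[h,h]=-s^2\Psi_*\|h\|^2+A_f(h,h),$$
where
$$A_f(h,h')=\operatorname{Cov}(g''(f),hh')-4\gamma''(\|f\|^2)\langle f,h\rangle\langle f,h'\rangle .$$
If $(e_i)$ is an orthonormal basis of $V(\Omega)$, Lemma \ref{LmWick}(a) shows that the functions
$e_ie_j-\E e_ie_j$, $i\le j$, are orthogonal with norms at most $\sqrt2$. By Bessel's inequality,
the Hilbert--Schmidt norm of $A_f$ is bounded in terms of $s$. Let $\pi_f$ be the projection to the
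span of its eigenvectors with eigenvalue at least $s^2\Psi_*/2$. The rank of $\pi_f$ is bounded.

Let $f',f''$ be maximizers within distance $\delta_0$ of $f$, and let $h=f'-f''$. Their midpoint is
admissible, so
$$0\le\Psi(f')+\Psi(f'')-2\Psi\big(\tfrac{f'+f''}2\big)=\tfrac14\Psi''(f)[h,h]+O(\delta_0\|h\|^2).$$
For small $\delta_0$ this gives $A_f(h,h)\ge\frac34s^2\Psi_*\|h\|^2$, and therefore
\begin{equation}\label{Graph}
\|f'-f''\|\le C_0\|\pi_f(f'-f'')\| .
\end{equation}
The constants $\delta_0,C_0$ and the bound on the rank depend neither on $f$ nor on the system.

\subsubsection*{Step 3. A locally compact group}
By \eqref{Graph}, the size of an $\eps$-separated set of maximizers within $\delta_0$ of $f$ is
bounded, uniformly over all ergodic extensions of the system. Pass successively to extensions in
which this size is maximal for $\eps=1,\frac12,\frac13,\dots$, and take the inverse limit. No
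further ergodic extension has a new maximizer within $\delta_0$ of $f$. Do the same for a countable
dense set of maximizers, and repeat the whole procedure countably many times.

In the resulting system, let $\cM$ be the set of maximizers which can be joined to $f$ by a finite
sequence of maximizers with steps shorter than $\delta_0/2$. By induction on the number of steps,
every element of $\cM$ appears at a finite stage, and $\cM$ does not grow in any ergodic extension.
The set $\cM$ is closed and $\tau$-invariant. Let $\Omega^+$ be the factor which it generates. Any two
ergodic extensions of $\Omega^+$ have a common ergodic extension, so $\cM$ does not grow in ergodic
extensions of $\Omega^+$ either.

Let $Z^+$ be the group of automorphisms of $\Omega^+$ which commute with $\tau$ and preserve $\cM$,
with the strong operator topology. Consider an ergodic self-joining of $\Omega^+$ with
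$\|\tilde f-f\|<\delta_0/2$. In it the two copies of $\cM$ coincide, hence so do the two
$\sigma$-algebras. Thus
\begin{equation}\label{IsGraph}
\text{such a joining is the graph of an element of }Z^+ .
\end{equation}

By \eqref{Graph}, the set $\cM_k$ of maximizers reached from $f$ in $k$ steps is relatively
compact. If $\|zf-f\|<\delta_0/2$, then $z^{\pm1}\cM_k\subset\cM_{k+1}$. By the Arzel\`a--Ascoli
theorem these $z$ form a relatively compact set. So $Z^+$ is locally compact.

\subsubsection*{Step 4. A Lie group}
Let $\cU$ be the open set of $z\in Z^+$ such that $\|zf-f\|<\delta_0/2$ and
$\|(z^{-1}-1)\pi_f\|<1/(2C_0)$. Suppose that $z,z^2,\dots,z^n\in\cU$. Writing
$z^nf-f=\sum_{j<n}z^j(zf-f)$, applying $\pi_f$ and using \eqref{Graph}, we get
\begin{equation}\label{Escape}
\|z^nf-f\|\ge\frac n{2C_0}\|zf-f\| .
\end{equation}

The Gleason--Yamabe theorem \cite{Tao} says that there are an open subgroup $Z'\subset Z^+$ and a
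compact normal subgroup $Z''\subset Z'$, contained in $\cU$, such that $Z'/Z''$ is a Lie group. We
may take this Lie group to be connected. By \eqref{Escape}, $Z''$ fixes $f$, and by normality it
fixes $Z'f$ pointwise. Let $\Omega$ be the factor generated by $Z'f$, and let $Z$ be the quotient of
$Z'/Z''$ by the kernel of its action on $\Omega$. The connected group $\{\tau_x\}$ lies in $Z'$ and
moves $f$. This gives (Z1).

Elements of $Z$ close to the identity have lifts in $\cU$, and short pieces of one parameter
subgroups lift to $Z'/Z''$. So \eqref{Escape} gives $\|e^{X/n}f-f\|=O(1/n)$ for small $X\in\fz$. Thus
$f$ is in the domain of every generator, and it is a $C^1$ vector.

\subsubsection*{Step 5. The tuple}
Let $\cV$ be the closed span of the vectors $\Pi_Izf$, $z\in Z$. The representation of $Z$ on $\cV$
decomposes into representations on the spaces $\cV_t$, with cyclic $C^1$ vectors $f_t$. Let
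$\mathfrak s_t=\{X:Xf_t=0\}$. The Lie algebra of the kernel on $\cV_t$ is the ideal
$\fn_t=\bigcap_z\Ad_z\mathfrak s_t$.

If a subspace $\mathfrak h$ is not contained in $\fn_t$, then
$\{z:\mathfrak h\subset\Ad_z\mathfrak s_t\}$ is a proper analytic subset of $Z$, so it is null.
Let $k=\dim\fz$. By Fubini's theorem there are $z_1,\dots,z_k$ such that
$\mathfrak s_t\cap\bigcap_j\Ad_{z_j}\mathfrak s_t=\fn_t$ for a.e.\ $t$. The tuple
$\ff=(f,z_1f,\dots,z_kf)$ satisfies (Z2), because $Z$ acts faithfully.

Finally, lift an ergodic self-joining of $\Omega$ to an ergodic self-joining of $\Omega^+$. If
$\|\tilde\ff-\ff\|$ is small, then $\tilde\ff=z\ff$ by \eqref{IsGraph}, with $z$ in a fixed compact
subset of $Z^+$. By compactness, $z$ is close to the stabilizer of $\ff$. So $z\ff=z'\ff$ with $z'$
close to the identity, and $z'\in Z'$. Hence $\tilde\ff=e^X\ff$ with $X$ small. As $X\mapsto X\ff$ is
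injective, (Z3) follows. \qed

\section{The upper bound}\label{ScUpper}

\subsection{Macroscopic limits}
Here we prove Proposition \ref{PrUpper}.

The group $\BB=P_D\times P_d$ acts on $\Omega$ by $b\xi=e^{\iota_0(x)+\iota(y)}\xi$, where $b=(x,y)$.
Let $\BB_1$ be the product of the unit balls and put
$$N_t=\{(x,y):\ (s-t)^2\mid x,\ \ (s-t)^{r+2}\mid y\}.$$
For $t\ne t'$ we have $N_t+N_{t'}=\BB$, because $4\le D+1$ and $2(r+2)\le d+1$.

Fix a large integer $p$ and let $\Delta_R(x,y)=(Rx,R^py)$. We use the pointwise ergodic theorem
for increasing boxes \cite{Tem} and Egorov's theorem. They give a set $\Omega_0$, of measure as close
to $1$ as we wish, with the following property. For each $h$ in a prescribed countable subset of
$L^1$ and each rational box, the average of $b\mapsto h((\Delta_Rb)\xi)$ over the box tends to $\E h$,
uniformly in $\xi\in\Omega_0$, as $R\to\infty$ through integers. We prescribe the countably many
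functions used below, their squares, and the squared errors of their approximations by
continuous functions on a compact model of $\Omega$. We also require, for $\xi\in\Omega_0$, that the
Fourier transform of each path $b\mapsto h(b\xi)$ is supported in the $\BB$-spectrum of $h$, and that
the paths of $\ff$ form a relatively compact subset of $L^2_{loc}$.

Let $R_n\to\infty$ and $\xi_n,\tilde\xi_n\in\Omega_0$. Along a subsequence, the images of Lebesgue
measure under $b\mapsto(b,(\Delta_{R_n}b)\xi_n,(\Delta_{R_n}b)\tilde\xi_n)$ converge to a measure
$db\,d\lambda_b$. Almost every $\lambda_b$ is a $\BB$-invariant self-joining of $\Omega$. We call
$(\lambda_b)$ a \emph{macroscopic limit}. For prescribed $h,h'\in L^2$, the functions
$h((\Delta_{R_n}b)\xi_n)\,h'((\Delta_{R_n}b)\tilde\xi_n)$ converge to $\lambda_b(h\tilde h')$ as
tempered distributions. The same construction applies to any finite number of sequences.

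\begin{lemma}\label{LmTransport}
Let $(\lambda_b)$ be a macroscopic limit and let $v,w\in\cV$.

(a) We have $\lambda_b(\Pi_Iv\cdot\tilde w)=\int_IC_{v,w}(b,t)\,dt$, where for a.e.\ $t$ the function
$C_{v,w}(\cdot,t)$ is invariant under translation by $N_t$. If $v\in\cV^0$, then
$\lambda_b(v\tilde w)$ does not depend on $y$.

(b) For a.e.\ $b$, almost all $\tau$-ergodic components of $\lambda_b$ give the same integral to
$v\tilde w$.
\end{lemma}

\begin{proof}
Joinings commute with the $\Pi_I$, so the density exists and $|C_{v,w}|\le|v_t||w_t|$. The
$\BB$-spectrum of $\cV_t$ consists of points $(a\,\ev_t,\eta)$ with
$\eta=\sum_{j\le r}c_j\ev_t^{(j)}\in P_d^*$. For $0\le l\le r$, let $\cX_l$ be the set of such
$\eta$, with $t\in\R$, whose last nonzero coefficient is $c_l$. Since $2(r+2)\le d+1$, these sets are
disjoint, and $(t,c)\mapsto\eta$ is an injective immersion onto each of them. The tangent space
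at $(t,c)$ lies in the span of $\ev_t^{(j)}$, $j\le r+1$.

By density we may take $v$ and $w$ from a countable set of vectors, for each of which either
$\eta=0$ on the spectrum or $\eta$ ranges over the image of a compact set of parameters in one
$\cX_l$. Let $I$ be a closed rational interval, $H_I=\Pi_Iv\cdot\Pi_I\tilde w$, and let $\cK_I$ be the
sum of the spectra of the two factors. Let $H_I^n(b)$ be the value of $H_I$ along the $n$-th pair of
orbits. Its Fourier transform is supported in $\Delta_{R_n}\cK_I$. If $k=(k_x,k_y)\in\cK_I$ is small,
then $k_x$ is a short chord of $\Sigma$, and $k_y$ is zero or a short chord of some $\cX_l$. Therefore
\begin{equation}\label{Chord}
(k_x,0)\text{ and }(0,k_y)\text{ make angles }O(|k|)\text{ with }N_t^\perp\text{ for some }t\in I.
\end{equation}

(a) By \eqref{Chord}, the weak limit $\int_IC_{v,w}\,dt$ of $H^n_I$ has Fourier support in the set of
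$k$ whose two parts make angles $O(|I|)$ with $N_t^\perp$, for any $t\in I$. Divide by $|I|$ and
shrink $I$ to a Lebesgue point $t$. The bounded function $C_{v,w}(\cdot,t)$ then has Fourier support
in $N_t^\perp$, so it is $N_t$-invariant. If $v\in\cV^0$, then either $w\perp\cV^0$ and
$\lambda_b(v\tilde w)=0$, or $w\in\cV^0$ and neither factor depends on $y$.

(b) Let $I,J$ be disjoint closed rational intervals. We claim that for $k\in\cK_I$ and
$k'\in\cK_J$ with $|k-k'|$ small,
\begin{equation}\label{Transv}
|k_x|\le C|k_x-k_x'|,\qquad|k_y|\le C|k_y-k_y'| .
\end{equation}
Suppose first that $k=k'$. Independence of four evaluations gives $k_x=0$. So the two summands of
$k$ have the same $t\in I$, and those of $k'$ have the same $t'\in J$. Then
$k\in N_t^\perp\cap N_{t'}^\perp=\{0\}$. By compactness, $k$ and $k'$ are small whenever $k-k'$ is.
Now \eqref{Transv} follows from \eqref{Chord} and the transversality of $N_t^\perp$ and
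$N_{t'}^\perp$.

Let $\chi_0,\psi$ be Schwartz functions on $\BB$, with $\hat\chi_0$ compactly supported and
$\hat\psi=1$ on a sufficiently large ball. By \eqref{Transv}, $H_I^n-\psi*H_I^n$ and $\chi_0H_J^n$
have disjoint Fourier supports for large $n$. The functions $\psi*H_I^n$ converge locally
uniformly and the $H_J^n$ converge weakly in $L^2_{loc}$, with uniform polynomial bounds. Letting
$n\to\infty$, and then letting $\psi$ tend to the Dirac mass, we obtain
$$\lambda_b(H_IH_J)=\lambda_b(H_I)\lambda_b(H_J)\quad\text{for a.e. }b.$$

Let $\bar H_I=\E_{\lambda_b}(H_I|\cI)$. The $\tau$-spectra of $H_I$ and $H_J$ meet only at $0$, so
$\lambda_b(H_IH_J)=\lambda_b(\bar H_I\bar H_J)$. Thus $\bar H_I$ and $\bar H_J$ are uncorrelated. Also
$|\bar H_I|\le\|\Pi_Iv\|\|\Pi_Iw\|$, since $\Omega$ is ergodic. By continuity the same holds for
adjacent intervals. For any partition of $[0,1]$, the variance of
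$\E_{\lambda_b}(v\tilde w|\cI)=\sum_I\bar H_I$ is therefore at most
$\sum_I\|\Pi_Iv\|^2\|\Pi_Iw\|^2$. This tends to zero with the mesh.
\end{proof}

\subsection{Polynomial separation}
Put $\delta(b)^2=\lambda_b(|\tilde\ff-\ff|^2)$. If $\delta(b)<\delta_1$, then Lemma
\ref{LmTransport}(b) and (Z3) show that on almost every component $\tilde\ff=e^X\ff$ for some $X$.
The tuple $e^X\ff$ is determined by its scalar products with $\cV$, so it is the same on all
components. Thus
\begin{equation}\label{Align}
\tilde\ff=e^{X(b)}\ff\quad\lambda_b\text{-a.e.},\qquad|X(b)|\le C\delta(b).
\end{equation}

\begin{lemma}\label{LmGrowth}
There is $C_1$, independent of $p$ and of the macroscopic limit, such that
$\delta(b)\le C_1(1+|b|)^{C_1}\|\delta\|_{L^2(\BB_1)}$ for a.e.\ $b$.
\end{lemma}

\begin{proof}
By Lemma \ref{LmTransport}(a), $\delta(b)^2=\int_0^1\cE(b,t)\,dt$, where $\cE(\cdot,t)$ is
$N_t$-invariant and $0\le\cE\le4|\ff_t|^2\le C$. When $\delta(b)<\delta_1$, \eqref{Align} gives
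$\cE(b,t)\le|(X(b)\ff)_t|^2$. So in all cases $\cE(b,t)\le\omega(t)\delta(b)^2$ for a fixed
$\omega\in L^1[0,1]$. Hence there is $\theta>0$ such that
\begin{equation}\label{Spread}
\delta(b)^2\le2\int_{[0,1]\setminus E}\cE(b,t)\,dt\qquad\text{whenever }|E|\le2\theta .
\end{equation}

The scalar product $\langle x,(s-t)^D\rangle$ is a polynomial in $t$ of norm comparable to $|x|$. So
it is much smaller than $|x|$ only on a set of $t$ of small measure. The same holds for $y$.
Consequently there is $c>0$ such that, for every $b\in(1+c)\BB_1$, the space $b+N_t$ meets
$(1-c)\BB_1$ for all $t$ outside a set of measure $2\theta$. Use this set in \eqref{Spread} and
integrate over $b$. By $N_t$-invariance we get
$\int_{(1+c)\BB_1}\delta^2\le C\int_{\BB_1}\delta^2$. The argument applies to every dilate of $\BB_1$,
so
\begin{equation}\label{Doubling}
\int_{S\BB_1}\delta^2\le CS^C\int_{\BB_1}\delta^2\qquad(S\ge1).
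\end{equation}

Let $\varrho_t$ be the probability measure on the unit ball of $N_t$ with a fixed smooth radial
density. Then $\cE(\cdot,t)=\varrho_t*\cE(\cdot,t)\le\omega(t)\,\varrho_t*\delta^2$. Apply this twice,
the second time together with \eqref{Spread} for $E=[t-\theta,t+\theta]$. We find
$$\delta^2\le2\iint_{|t-t'|>\theta}\omega(t)\omega(t')\,\varrho_t*\varrho_{t'}*\delta^2\,dt\,dt'.$$
Since $N_t+N_{t'}=\BB$, the measures $\varrho_t*\varrho_{t'}$ occurring here have uniformly bounded
densities. The lemma now follows from \eqref{Doubling}.
\end{proof}

Let $\cP$ be the space of polynomial maps $X:\BB\to\fz$ of degree at most $C_1$ such that
$(X(b)\ff)_t$ is $N_t$-invariant for a.e.\ $t$, and the projection of $X(b)\ff$ to $\cV^0$ does not
depend on $y$.

\begin{lemma}\label{LmLinear}
(a) We have $\cP=\cP_0\oplus\cC$, where the elements of $\cP_0$ depend only on $x$, and those of
$\cC$ are viewed as linear functions of $y$.

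(b) For every bounded set $\BB'\subset\BB$ and every $\eps>0$ the following holds for all small
$\alpha>0$. If a macroscopic limit has $\|\delta\|_{L^2(\BB_1)}\le\alpha$, then \eqref{Align} holds on
$\BB'$, and $\|X-X^*\|_{L^2(\BB')}\le\eps\alpha$ for some $X^*\in\cP$.
\end{lemma}

\begin{proof}
(a) The derivatives at $0$ of $X\in\cP$ are multilinear maps which take values in $\fn_t$ as soon as
one argument lies in $N_t$. Suppose that $X$ has a term of degree at least two involving $y$. Fixing
all arguments but two, we obtain a bilinear map forbidden by \eqref{NoBilinear}.

(b) Take a sequence of macroscopic limits with $\alpha_k\to0$. By Lemma \ref{LmGrowth}, the maps
$X_k$ are defined on balls exhausting $\BB$, and $|X_k(b)|/\alpha_k\le C(1+|b|)^{C_1}$. Along a
subsequence, $X_k/\alpha_k$ converges weakly to some $X^*$. It suffices to show that $X^*\in\cP$ and
that the convergence is strong in $L^2_{loc}$.

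By Lemma \ref{LmTransport}(a), $(e^{X_k(b)}\ff-\ff)_t$ is $N_t$-invariant, and the projection of
$e^{X_k(b)}\ff-\ff$ to $\cV^0$ does not depend on $y$. Since
$e^{X_k}\ff-\ff=X_k\ff+o(\alpha_k)$ locally uniformly, $X^*\ff$ has the same two properties.

Define operators $\cG_t$ on $\fz$ by $\langle\cG_tX,X'\rangle=\langle(X\ff)_t,(X'\ff)_t\rangle$. By
(Z2), $\int_E\cG_t\,dt$ is invertible if $|E|$ is close to $1$. The Fourier transform of $\cG_tX^*$ is
supported in $N_t^\perp$. A nonzero frequency lies in at most one $N_t^\perp$, so a small
neighborhood of it misses $N_t^\perp$ for all $t$ in such a set $E$. Hence the Fourier transform of
$X^*$ is supported at $0$, and $X^*\in\cP$.

Finally, average $(e^{X_k}\ff-\ff)_t$ with respect to $\varrho_t$, take the scalar product with
$(X'\ff)_t$, and integrate over $t$. This gives
$$\Big(\int_0^1\cG_t\,dt\Big)X_k=\Big(\int_0^1\cG_t\varrho_t\,dt\Big)*X_k+o(\alpha_k)
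\quad\text{in }L^2_{loc}.$$
A large frequency is far from $N_t^\perp$ for most $t$. So the compactly supported measure on the
right has Fourier transform tending to zero at infinity. Convolution with it turns weak
convergence into strong convergence in $L^2_{loc}$.
\end{proof}

\subsection{Proof of Proposition \ref{PrUpper}}
Let
$$\dist_R(\xi,\tilde\xi)^2=\int_{\BB_1}|\ff((\Delta_Rb)\xi)-\ff((\Delta_Rb)\tilde\xi)|^2\,db .$$
By Lemma \ref{LmLinear}(a), the maps $X\mapsto X\circ\Delta_S$, $S\ge1$, are diagonal in a fixed basis
of $\cP$. Their eigenvalues are at least $1$ and their determinant is $S^{p\rho+C_2}$, where $C_2$
does not depend on $p$.

We claim that there is $C_3$ with the following property. For every integer $S\ge2$, all small
$\alpha$ and all large $R$, a subset of $\Omega_0$ of $\dist_R$-diameter at most $\alpha$ contains at
most $C_3S^{p\rho+C_2}$ points which are $\alpha/2$-separated for $\dist_{SR}$.

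To see this, suppose that there are $J$ such points $\xi_n^1,\dots,\xi_n^J$ along a sequence
$R_n\to\infty$, and take their joint macroscopic limit. Lemma \ref{LmLinear}(b), applied to the pairs
$(\xi_n^1,\xi_n^j)$ on $\Delta_S\BB_1$, gives maps $X_j$ and polynomials $X_j^*$. The $j$-th copy of
$\ff$ equals $e^{X_j(b)}$ applied to the first copy. So the distance between the $j$-th and $j'$-th
copies is at most $C|X_j(b)-X_{j'}(b)|$. Taking $\eps$ small, we get
$$\|X_j^*\|_{L^2(\BB_1)}\le C\alpha,\qquad
\|(X_j^*-X_{j'}^*)\circ\Delta_S\|_{L^2(\BB_1)}\ge\alpha/C\quad(j\ne j'),$$
with $C$ independent of $S$. Comparing volumes in $\cP$ proves the claim.

Fix $S\ge C_3$. For each fixed $R$, the set $\Omega_0$ is totally bounded for $\dist_R$. Iterate the
claim along a geometric progression of ratio $S$, and use that $\dist_R\le C_S\dist_{R'}$ for
$R\le R'\le SR$. We find that for every $\alpha>0$ and all large $R$, the set $\Omega_0$ is covered by
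fewer than $R^{p\rho+C_2+2}$ sets of $\dist_R$-diameter $\alpha$.

Choose one path from each set, and use the zero path off $\Omega_0$. Since $\alpha$ and the measure of
$\Omega\setminus\Omega_0$ are arbitrarily small, we obtain at most $R^{p\rho+C_2+2}$ functions on
$\BB_1$ which approximate the rescaled path of $\ff$ with mean square error tending to zero. By
Fubini's theorem and stationarity, their restrictions to a suitable slice $x=\mathrm{const}$
approximate $y\mapsto\ff(e^{R^p\iota(y)}\xi)$ in the same sense. Take $R=\lceil M^{1/p}\rceil$. Then
$\ff$ has complexity at most $\rho+(C_2+3)/p$, and $p$ is arbitrary. \qed

\section{The lower bound}\label{ScLower}

Here we prove Proposition \ref{PrLower}. We apply a random symmetry $e^Y$, $Y\in\fa$, to a known
point $\xi$. Then we estimate from below the information about $Y$ contained in the element of
$\cN_M$ closest to $[\ff]_M(e^Y\xi)$.

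\subsection{Setting}
The $\Pi_I$ and the action of $\fa$ have a joint spectral decomposition over points
$z=(t,\zeta)\in[0,1]\times\fa^*$. Put $\eta=\zeta\circ\iota$. For a.e.\ $z$, the functional $\zeta$
vanishes on $\fa\cap\fn_t$. Hence
\begin{equation}\label{Coeff}
\zeta(\kappa(q))=\sum_{l\le r+1}c_l(z,\kappa)\,q^{(l)}(t)\qquad(\kappa\in\cC,\ q\in P_d),
\end{equation}
where $c(z,\kappa)=(c_l(z,\kappa))_l$ is linear in $\kappa$ and $|c(z,\kappa)|\le C|\zeta||\kappa|$.

If $c(\cdot,\kappa)$ vanishes a.e.\ on $\{\eta\neq0\}$, then the entries of $\kappa(q)\ff$ lie in
$\cV^0$. By the definition of $\cC$ this forces $\kappa=0$. Choose a symmetric compact set
$\cS\subset P_d^*$ which is a union of images of compact parameter sets in the $\cX_l$. Let
$w=1_\cS(\eta)\ff$ and let $\nu$ be its spectral measure, summed over the entries. If $\cS$ is large
enough, then
\begin{equation}\label{Span}
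c(\cdot,\kappa)=0\quad\nu\text{-a.e.}\quad\Longrightarrow\quad\kappa=0 .
\end{equation}
The $t$-marginal of $\nu$ has bounded density. On $\cS$ the variable $t$ is a Lipschitz function of
$\eta$. We extend it to a Lipschitz function $t(\eta)$ on $P_d^*$.

Let $\cL$ be the span of the functions $t^jc_l(z,\kappa)$, $j\le d$, and let $k=\dim\cL$. This space
contains $\zeta(Y)$ for every $Y\in\fa$. Every bounded set $A$ of points $z$ has a \emph{frame}, by
which we mean a subset $F$ of at most $k$ points such that
\begin{equation}\label{Frame}
\sup_A\ell^2\le4k\sum_{z\in F}\ell(z)^2\qquad(\ell\in\cL).
\end{equation}
Indeed, choose points at which the determinant of a basis of $\cL|_A$ is at least half of its
supremum, and use Cramer's rule. We fix a frame for each set that occurs.

Put $h=d-2r-2$ and $m=\dim\fa$. Suppose that $\ff$ has complexity at most $\beta<\rho h/(r+2)$.
Choose a large integer $B$ and a small $\gamma>0$ with
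\begin{equation}\label{Choice}
\beta(B+1)<(1-\gamma)(1-2\gamma)(B-1)\frac{\rho h}{r+2}.
\end{equation}
Set
$$i_0=\rho^2+1,\qquad N_1=3dB^{i_0},\qquad N=(\rho^2(i_0+1)+1)(N_1+1),\qquad c_0=\frac1{4m}.$$
We will choose a small $\eps$ with $1/\eps$ an integer, then a large integer $K$, and finally let
$n\to\infty$ through multiples of $1/\eps$. Put
$$\varsigma=K^{-h},\qquad n_i=B^in,\qquad M_i=K^{(B+1)n_i},\qquad l_j=n+j\eps n .$$
An \emph{interval of level $l$} is a $K$-adic interval of length $K^{-l}$. We use the levels
$n\le l\le n_{i_0}$. Every $n_i$ is one of the $l_j$. Let $\cN_i(\xi)$ be the element of $\cN_{M_i}$
closest to $[\ff]_{M_i}(\xi)$. For a bounded set $A$ define a norm on $\fa$ by
$$p_A(Y)^2=K^{-2Nn}|Y|^2+\sup_A\zeta(Y)^2 .$$

\subsection{Prediction of phases}
Let $Q$ be a positive definite quadratic form on $\fa$. Let $Y$ have density proportional to
$e^{-Q/2}$ and be independent of $\xi$. Denote by $\err_i(z,Q)$ the least mean square error in
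predicting $e^{\sqrt{-1}\zeta(Y)}$ from $\xi$ and $\cN_i(e^Y\xi)$. Then
\begin{equation}\label{Monotone}
Q'\ge Q\quad\Longrightarrow\quad\err_i(z,Q')\le\err_i(z,Q).
\end{equation}
Indeed, $Y$ is a sum of independent Gaussian vectors $Y_1+Y_2$, where $Y_2$ corresponds to $Q'$.
Revealing $Y_1$ can only help, and $e^{Y_1}\xi$ has the same law as $\xi$.

\begin{lemma}\label{LmPredict}
Fix $j$ and let $n_i\le l_j<n_{i+1}$. Let $E$ be a set, depending on $n$, which is symmetric under
$\zeta\mapsto-\zeta$, lies in $\{|\zeta|\le K^n\}$, and satisfies $\nu(E^c)\to0$. For an interval $I$ of
level $l_j$ let $F_I$ be the frame of $E_I=E\cap\{t\in I\}$, and put
$$Q_I(Y)=K^{-2c_0n}\Big(K^{-2Nn}|Y|^2+\sum_{F_I}\zeta(Y)^2\Big).$$
Then $\sum_I\int_{E_I}\err_i(z,Q_I)\,d\nu\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Write $M=M_i$, $[\cdot]=[\cdot]_M$ and $w_I=1_{E_I}w$. Note that $M|I|\ge K^n$. Let
$$O_I=\{\eta:\ \dist(\eta,\cS)\le M^{-1/2},\ t(\eta)\in I\},$$
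and let $\hat\Pi_I$ be the Fourier projection in $L^2(P_d)$ to the frequencies $MO_I$. If $\nu_\ff$ is
the spectral measure of $\ff$, then
$$\E\|\hat\Pi_I[\ff]-[\Pi_Iw]\|^2=C\iint|\hat\chi(\theta)|^2\,
|1_{O_I}(\eta+\theta/M)-1_\cS(\eta)1_I(t)|^2\,d\theta\,d\nu_\ff .$$
The sum of these quantities over $I$ tends to zero, because $\cS$ is closed, $M|I|\to\infty$, and the
$t$-marginal has bounded density. The $\hat\Pi_I$ are mutually orthogonal projections. Therefore
\begin{equation}\label{LocalError}
\sum_Ie_I\to0,\qquad\text{where}\quad e_I=\E\|\hat\Pi_I\cN_i-[w_I]\|^2 .
\end{equation}

Let $v\in\cV$ have spectral measure $\nu_v\le4\nu|_{E_I}$. By Lemma \ref{LmWick}(a),
$$\operatorname{Var}\|[v]\|^2=2\iint|\widehat{\chi^2}(M(\eta-\eta'))|^2d\nu_vd\nu_v
\le C\iint_{I\times I}\frac{dt\,dt'}{(1+M|t-t'|)^2}\le\frac{C|I|}M .$$
Also $\E\|[v]\|^2=\|v\|^2$. By Chebyshev's inequality,
\begin{equation}\label{Conc}
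\big|\,\|[v](\xi)\|^2-\|v\|^2\big|\le|I|/n
\end{equation}
outside a set of $\xi$ of measure $Cn^2K^{-n}$.

With probability tending to one we have $Q_I(Y)\le n$. By \eqref{Frame}, this ellipsoid has a
$1/n$-net for the norm $p_{E_I}$ with at most $(Cn^2K^{c_0n})^m$ points. Since $2mc_0=1/2$, with
probability tending to one \eqref{Conc} holds simultaneously for all entries of all
$(e^{Y_1}-e^{Y_2})w_I$ with $Y_1,Y_2$ in the net.

Let $\hat Y$ be the point of the net minimizing $\|\hat\Pi_I\cN_i(e^Y\xi)-[e^{\hat Y}w_I](\xi)\|$. It
depends only on $\xi$ and $\cN_i(e^Y\xi)$. Let $Y'$ be the point of the net closest to $Y$. Then
$$\|[(e^{\hat Y}-e^{Y'})w_I](\xi)\|\le2\|\hat\Pi_I\cN_i(e^Y\xi)-[w_I](e^Y\xi)\|
+2\|[(e^Y-e^{Y'})w_I](\xi)\| .$$
On the event $Q_I(Y)\le n$, the mean square of the right side is at most $8e_I+C|I|/n^2$. Now use
\eqref{Conc}, and the bound $\|w_I\|^2\le C|I|$ on the exceptional events. We get, uniformly in $I$,
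$$\E\int_{E_I}|e^{\sqrt{-1}\zeta(\hat Y)}-e^{\sqrt{-1}\zeta(Y)}|^2d\nu
=\E\|(e^{\hat Y}-e^Y)w_I\|^2\le Ce_I+o(|I|).$$
The lemma follows from \eqref{LocalError}.
\end{proof}

Let $E_0$ be the set of $z$ with $|\zeta|\le K^n$ at which \eqref{Coeff} holds. Given $E_j$, form the
$Q_I$ of Lemma \ref{LmPredict} with $E=E_j$, and put
$$E_{j+1}=\{z\in E_j:\ \err_i(z,Q_I)\le\varsigma^2\},$$
where $I$ is the interval of level $l_j$ containing $t$. The number of steps does not depend on $n$.
By the lemma and induction, $\nu(E_j^c)\to0$ for every $j$.

\subsection{Choice of base points}
Consider points $z_a=(t_a,\zeta_a)$, $1\le a\le\rho$. For $l_j\le l<l_{j+1}$, let $A_{a,l}$ be the
part of $E_{j+1}$ lying over the interval of level $l$ which contains $t_a$. Let $F_{a,l}$ be its
frame. The sets $A_{a,l}$ decrease as $l$ increases. For large $K$ and $n$ we can choose the $z_a$ so
that:

(A1) $\sum_a|c(z_a,\kappa)|^2\ge p_0|\kappa|^2$, where $p_0>0$ does not depend on $K$ or $n$;

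(A2) every $z_a$ lies in every $E_j$;

(A3) $|t-t_a|\ge K^{-2l}$ on $F_{a,l}$, for all $a$ and $l$;

(A4) for each $a$ and each $i<i_0$, we have $|t-t_a|\ge K^{-l-\gamma}$ on $F_{a,l}$ for all but
$\gamma(B-1)n_i$ of the levels $l\in[n_i,n_{i+1})$.

To see this, sample the $z_a$ independently from the normalized measure $\nu$. By \eqref{Span}, (A1)
holds with a fixed positive probability if $p_0$ is small. The probability of (A2) tends to one. A
frame depends on $t_a$ only through the interval containing it. So the probability that $t_a$ is
within $uK^{-l}$ of a point of $F_{a,l}$ is at most $Cu$. Hence (A3) fails with probability
$O(nK^{-n})$, and by Markov's inequality (A4) fails with probability $O(K^{-\gamma})$.

\begin{lemma}\label{LmSubspaces}
For large $n$ there are $i<i_0$ and subspaces $\fa_1,\dots,\fa_\rho\subset\fa$ with
$\sum_a\dim\fa_a\ge\rho/(r+2)$ such that the following holds. For every $Y\in\fa_a$ we have
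$\zeta(Y)=(t-t_a)^h\ell(z)$ for some $\ell\in\cL$, and
\begin{equation}\label{Fresh}
K^{-2Nn}|Y|^2+\sum_{a'<a}\ \sum_{l\ge n_i}\ \sum_{F_{a',l}}\zeta(Y)^2
\le\sum_{F_{a,n_{i+1}}}\zeta(Y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $a\le\rho$ and $i\le i_0$ define a quadratic form on $\cC$ by
$$H_{a,i}(\kappa)=\sum_{a'\le a}\ \sum_{l\ge n_i}\ \sum_{z\in F_{a',l}}|c(z,\kappa)|^2,\qquad
H_{0,i}=0 .$$
These forms have $\rho^2(i_0+1)$ eigenvalues in total. By the choice of $N$ there is an integer
$N_0\in[1,N-N_1]$ such that no eigenvalue lies in $[K^{-2(N_0+N_1)n},K^{-2N_0n}]$. Let $r_{a,i}$ be
the number of eigenvalues of $H_{a,i}$ above this gap. It is nonincreasing in $i$. Since
$i_0>\rho^2$, there is $i<i_0$ such that $r_{a,i}=r_{a,i+1}$ for all $a$. Call this common value
$r_a$. We have $r_0=0$, and $r_\rho=\rho$ by (A1), (A2) and \eqref{Frame}.

Let $\cC_a$ be the intersection of the span of the small eigenvectors of $H_{a-1,i}$ with the span of
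the large eigenvectors of $H_{a,i+1}$. Then $\dim\cC_a\ge r_a-r_{a-1}$, so
$\sum_a\dim\cC_a\ge\rho$. Write $F=F_{a,n_{i+1}}$. The difference $H_{a,i+1}-H_{a-1,i+1}$ is a sum
over $O(n)$ points of $A_{a,n_{i+1}}$. So \eqref{Frame} gives
$$\sum_F|c(z,\kappa)|^2\ge\frac{K^{-2N_0n}}{Cn}|\kappa|^2\qquad(\kappa\in\cC_a).$$

Let $q_j=(s-t_a)^j$ for the $r+2$ values $d-r-1\le j\le d$. By \eqref{Coeff},
$$\zeta(\kappa(q_j))=\sum_{l\le r+1}\frac{j!}{(j-l)!}\,(t-t_a)^{j-l}c_l(z,\kappa).$$
This has the form $(t-t_a)^h\ell$ with $\ell\in\cL$. The matrix $(j!/(j-l)!)$ is equivalent to a
Vandermonde matrix, so it is invertible. Hence
$|t-t_a|^d|c(z,\kappa)|\le C\max_j|\zeta(\kappa(q_j))|$. By (A3),
$$\sum_j\sum_F\zeta(\kappa(q_j))^2\ge\frac{K^{-2N_0n-4dn_{i_0}}}{Cn}|\kappa|^2
\qquad(\kappa\in\cC_a).$$

For some $j$, the $j$-th summand alone satisfies this bound, divided by $r+2$, on a subspace
$\cC_a'\subset\cC_a$ of dimension at least $\dim\cC_a/(r+2)$. Otherwise the spans of the small
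eigenvectors of the $r+2$ summands would have a nonzero common vector. Put
$\fa_a=\{\kappa(q_j):\kappa\in\cC_a'\}$. It has the same dimension as $\cC_a'$. For $Y=\kappa(q_j)$ the
left side of \eqref{Fresh} is at most $CK^{-2(N_0+N_1)n}|\kappa|^2$. Since $2N_1n=6dn_{i_0}$,
\eqref{Fresh} follows.
\end{proof}

\subsection{Proof of Proposition \ref{PrLower}}
Take $i$ from Lemma \ref{LmSubspaces}. Let $Y$ be Gaussian with density proportional to
$\exp(-K^{-2Nn}|Y|^2/2)$, independent of $\xi$, and let $\cN=\cN_i(e^Y\xi)$. Run through the points
$z\in F_{a,l}$ one at a time, in the order $a=1,\dots,\rho$ and, for each $a$,
$l=n_{i+1},n_{i+1}-1,\dots,n_i$. At each point reveal the observation
$$o_z=\zeta(Y)+\varsigma G_z,$$
where the $G_z$ are independent standard normal variables. Given $\xi$ and the past observations,
$Y$ is Gaussian with inverse covariance
$$Q(Y)=K^{-2Nn}|Y|^2+\varsigma^{-2}\sum_{\text{past }z}\zeta(Y)^2 .$$
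By the chain rule for mutual information,
\begin{equation}\label{Info}
\beta(B+1)n_i\log K\ge\log\#\cN_{M_i}\ge\sum_zJ_z,\qquad
J_z=I(\cN;o_z\,|\,\xi,\text{past})\ge0 .
\end{equation}

Call a level $l\in[n_i,n_{i+1})$, with $l_j\le l<l_{j+1}$, \emph{usable} for $a$ if the inequality
in (A4) holds at $l$, if $j\ge1$, and if
\begin{equation}\label{NoJump}
p_{A_{a,l_{j-1}}}\le K^{c_0n/2}\,p_{A_{a,l_{j+1}}} .
\end{equation}
The unit balls of the norms $p_{A_{a,l}}$ increase with $l$, and the ratio of any two of their
volumes is at most $CK^{m(N+1)n}$. Each failure of \eqref{NoJump} increases the volume by a factor
of at least $K^{c_0n/2}/m$. So the number of failures is bounded in terms of $m$ and $N$. Choose
$\eps$ so small that the failures and the value $j=0$ account for at most $\gamma n$ levels. Then at
least $(1-2\gamma)(B-1)n_i$ levels are usable for each $a$.

We claim that for a usable level,
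\begin{equation}\label{Gain}
\sum_{z\in F_{a,l}}J_z\ge\dim\fa_a\cdot h(1-\gamma)\log K-C,
\end{equation}
where $C$ does not depend on $K$ or $n$. Summing \eqref{Gain} over $a$ and $l$, and taking $K$ large,
we contradict \eqref{Info} and \eqref{Choice}. So it remains to prove \eqref{Gain}.

\subsubsection*{One observation}
Let $z\in F_{a,l}$, and let $I$ be the interval of level $l_j$ containing $t_a$. The part of $E_j$
over $I$ is contained in $A_{a,l_{j-1}}$, and the frame $F_{a,l_{j+1}}$ has already been observed. By
\eqref{NoJump} and \eqref{Frame}, the current form satisfies $Q\ge Q_I$ for large $n$. Since
$z\in E_{j+1}$, \eqref{Monotone} gives $\err_i(z,Q)\le\varsigma^2$. Absorb the conditional mean of $Y$
into $\xi$. We see that $o_z\bmod2\pi$ can be predicted from $\xi$, the past and $\cN$ with mean square
error $O(\varsigma^2)$. Its conditional differential entropy given these data is therefore at most
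$\log\varsigma+C$.

Given only $\xi$ and the past, $o_z$ is Gaussian with variance $\varsigma^2u_z^2$. Here $u_z^2\ge1$ is
the factor by which this observation multiplies $\det Q$. The density of $o_z\bmod2\pi$ is then at
most $C/\min(\varsigma u_z,1)$. Subtracting the two entropies, we obtain
\begin{equation}\label{OneObs}
J_z\ge\log\min(u_z,1/\varsigma)-C .
\end{equation}

\subsubsection*{One frame}
Let $Q^-$ and $Q^+$ be the forms before and after $F_{a,l}$ is observed. Let $Y\in\fa_a$, and write
$\zeta(Y)=(t-t_a)^h\ell$ and $L=\sup_{A_{a,l}}\ell^2$. By \eqref{Fresh},
$$Q^-(Y)\le2\varsigma^{-2}\sum_{l'>l}\sum_{F_{a,l'}}\zeta(Y)^2
\le4k\,\varsigma^{-2}K^{-2h(l+1)}L .$$
By (A4) and \eqref{Frame}, $Q^+(Y)\ge\varsigma^{-2}K^{-2h(l+\gamma)}L/(4k)$. Thus
$$Q^+\ge\Lambda^2Q^-\ \text{ on }\fa_a,\qquad\text{where}\quad
1\le\Lambda=\frac{K^{h(1-\gamma)}}{4k}\le\frac1\varsigma .$$

Suppose that exactly $k'$ points of $F_{a,l}$ have $u_z>\Lambda$. Their functionals $\zeta$ vanish on a
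subspace of $\fa_a$ of dimension at least $\dim\fa_a-k'$. These points do not change the determinant
of $Q$ restricted to that subspace. Any other point multiplies it by at most $u_z^2$. The total
factor is at least $\Lambda^{2(\dim\fa_a-k')}$. Hence
$$\sum_{z\in F_{a,l}}\log\min(u_z,\Lambda)\ge\dim\fa_a\cdot\log\Lambda .$$
Together with \eqref{OneObs} this proves \eqref{Gain}. This completes the proof of Proposition
\ref{PrLower}, and with it the proofs of Theorems \ref{ThCone} and \ref{ThMain}. \qed

\end{document}
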